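\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{maintheorem}[theorem]{Main Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{sublemma}{Lemma}[theorem]
\newtheorem{question}[theorem]{Question}

\renewcommand{\P}{{\mathbb P}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\tree}{{\mathcal T}}
\newcommand{\of}{\subseteq}
\newcommand{\elesub}{\prec}
\newcommand{\restrict}{{\upharpoonright}}
\newcommand{\concat}{{}^\frown}
\newcommand{\image}{\mathbin{\hbox{\tt\char'42}}}
\newcommand{\cof}{\mathop{\rm cof}}
\newcommand{\ZFC}{{\rm ZFC}}
\newcommand{\CBH}{{\rm CBH}}
\newcommand{\df}{\it}

\title[Making strongly compact cardinals supercompact]{Under the cofinal branch hypothesis, one Woodin cardinal lets strongly compact cardinals be made supercompact}
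\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose that there is a Woodin cardinal $\eta$ above a strongly compact cardinal $\delta$, and that the cofinal branch hypothesis holds for short nice iteration trees between $\delta$ and $\eta$. Then every strongly compact cardinal $\kappa>\eta$ is supercompact in a forcing extension by a poset of size at most $2^\kappa$. Consequently, every such cardinal can be made Laver indestructible, and every such cardinal can be used to force Martin's maximum. No supercompactness is assumed, and nothing is assumed about the interval between $\eta$ and $\kappa$. In particular, granted the branch hypothesis, two strongly compact cardinals with a Woodin cardinal between them have at least the consistency strength of a supercompact cardinal.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
Laver~\cite{Laver} proved that every supercompact cardinal $\kappa$ can be made indestructible by ${<}\kappa$-directed closed forcing. Bagaria, Hamkins, Tsaprounis and Usuba~\cite{BHTU} found the boundary of such results: a large cardinal property implying $\Sigma_3$-extendibility is never Laver indestructible. Strong compactness lies on the permitted side of this boundary, but it has resisted a Laver theorem. Apter and Gitik~\cite{ApterGitik} made a strongly compact cardinal fully indestructible, starting from a supercompact cardinal. From strong compactness alone one has indestructibility for particular posets, by the lottery preparation of Hamkins~\cite{Lottery} and by Usuba's theorem on Cohen forcing~\cite{ADU}. Apter and Hamkins~\cite{ApterHamkins} explained the difficulty. If a preparation of the usual kind, one with a closure point, makes $\kappa$ even indestructibly weakly compact, then $\kappa$ was supercompact to begin with.

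The problem is therefore bound up with the old question of whether strong compactness and supercompactness are equiconsistent. The notions can differ, by Menas~\cite{Menas}, and the least strongly compact cardinal can be the least measurable cardinal, by Magidor~\cite{Magidor}. The best evidence for equiconsistency has come from structural hypotheses of inner model theory. Goldberg~\cite{Goldberg} showed under the ultrapower axiom that every strongly compact cardinal is supercompact or a limit of supercompact cardinals. Neeman and Steel~\cite{NeemanSteelSubcompact} reached inner models with subcompact cardinals from failures of square at a Woodin cardinal, under an iterability hypothesis. In \ZFC, You~\cite{You} has recently shown that strongly compact cardinals reflect failures of the GCH, as supercompact cardinals do.

In this article we reach full supercompactness from an iterability hypothesis, and we do so by forcing, without building an inner model. The hypothesis $\CBH(\delta,\eta)$, stated precisely in section~\ref{Section.Background}, is the cofinal branch hypothesis of Martin and Steel~\cite{MartinSteel} for nice normal trees of length less than $\delta$ whose extenders lie between $\delta$ and $\eta$.

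\begin{maintheorem}\label{Theorem.Main}
Suppose that $\delta$ is strongly compact, that $\eta>\delta$ is Woodin, and that $\CBH(\delta,\eta)$ holds. Let $\kappa>\eta$ be any strongly compact cardinal.
\begin{enumerate}
 \item There is a forcing notion of size at most $2^\kappa$ that makes $\kappa$ supercompact. It can be chosen to add no subsets to any prescribed ordinal below $\kappa$.
 \item There is a set-forcing extension in which $\kappa$ is a Laver indestructible supercompact cardinal.
 \item There is a set-forcing extension in which $\kappa=\omega_2$ and Martin's maximum holds.
\end{enumerate}
\end{maintheorem}

Thus a single Woodin cardinal serves for all the strongly compact cardinals above it, however far away they are. Unlike the ultrapower axiom, the hypothesis concerns only extenders in $V_\eta$, and says nothing about ultrafilters on $\kappa$. For instance, the theorem allows $\kappa$ to be the first measurable cardinal above $\eta$. In that case the forcing must create the whole hierarchy of large cardinals that a supercompact cardinal reflects below itself.

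The Woodin cardinal and the branch hypothesis are used only to verify the hypothesis of the following theorem of \ZFC. We state it separately because it contains the main work.

\begin{maintheorem}\label{Theorem.Transfer}
Suppose that $\kappa$ is strongly compact. Suppose that for every set $S$ there are an extender embedding $e:V\to W$ and a $W$-generic filter $h\in V$, for a poset of rank less than $e(\kappa)$, such that $e\image S$ belongs to $W[h]$ and has size less than $e(\kappa)$ there. Then a forcing notion of size at most $2^\kappa$ makes $\kappa$ supercompact, and it can be chosen to add no subsets to any prescribed ordinal below $\kappa$.
\end{maintheorem}

The point is that $e$ need not have critical point $\kappa$. In our application its critical point is $\delta$ and the poset has size $e(\eta)$. This poset is too large to be of use for $\delta$, but it is small from the point of view of $\kappa$.

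We should be plain about what is not proved. Main theorem~\ref{Theorem.Main} is conditional on $\CBH(\delta,\eta)$, and it says nothing about the least strongly compact cardinal. It therefore does not settle the equiconsistency problem for a single cardinal.

The proof combines three known methods. The first is Woodin's extender algebra. The second is the capturing of antichains by end-extensions of elementary submodels, due to Foreman, Magidor and Shelah~\cite{FMS} and used by Woodin for the stationary tower~\cite{Larson}. That strong compactness suffices for arguments of this kind is the idea of Shelah's semistationary reflection~\cite[chapter XIII]{Shelah}, and end-extension by a fine measure is also used by Poveda~\cite{Poveda}. Here the submodels live in a generic extension and are not closed under its Skolem functions. The third is Radin forcing~\cite{Radin}, which we modify by giving the measure one sets Boolean values. Our proof of its Prikry property follows the pattern of~\cite{Gitik}. The use of Prikry-type forcing to string together posets having no closure goes back to Gitik~\cite{Gitik}, and was extended by Ben-Neria, Goldberg and Kaplan~\cite{BGK}.

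\section{Some background on iteration trees, and definitions}\label{Section.Background}

We use iteration trees and the copying construction as in~\cite{MartinSteel}. A short extender is {\df nice} if its length $\lambda$ is inaccessible and $V_\lambda$ is contained in its ultrapower. An iteration tree is {\df nice and normal} if each extender is nice in the model from which it is taken, the lengths increase, and each extender is applied to the earliest possible model. A tree on an inner model $W$ {\df lies in $(\delta,\eta)$} if each of its extenders has critical point above $\delta$ and is taken from the current image of $V_\eta^W$. The tree itself need not belong to $W$. The models of an iteration tree are always required to be wellfounded.

Say that a tree of limit length {\df can be continued} if it has a cofinal branch with wellfounded direct limit. A tree of successor length can be continued if every legal choice of the next extender yields a wellfounded ultrapower. Our hypothesis is the following.
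\begin{quote}
$\CBH(\delta,\eta)$: every nice normal iteration tree on $V$ that lies in $(\delta,\eta)$ and has length less than $\delta$ can be continued.
\end{quote}
Some restriction on the extenders is necessary, in view of the counterexamples of Neeman and Steel~\cite{NeemanSteelCBH}. The restriction to nice trees is the one customary in inner model theory; see~\cite{SteelBook}.

We need Woodin's genericity theorem in the following form.

\begin{theorem}[{Woodin, see \cite{Farah} and \cite[\S7.2]{SteelOutline}}]\label{Theorem.Woodin}
Suppose that $W_0$ is an inner model of \ZFC, that $\theta\leq\delta_0<\eta_0$, and that $\eta_0$ is Woodin in $W_0$. Suppose that every nice normal tree on $W_0$ lying in $(\delta_0,\eta_0)$, of any length, can be continued. Then for every $A\of\theta$ there is such a tree, with last model $W$ and iteration map $i:W_0\to W$, such that $A\in W[h]$ for some $W$-generic filter $h\in V$ on a poset contained in $V_{i(\eta_0)}^W$.
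\end{theorem}

The poset is the extender algebra on $\theta$ generators. The tree is built by applying at each stage a least extender that induces an axiom false of $A$.

Fix a natural number $n$ large enough that $V_\zeta$ satisfies the finitely many axioms of \ZFC\ needed below whenever $V_\zeta\elesub_{\Sigma_n}V$, and call such ordinals $\zeta$ {\df correct}. The following notion connects the two halves of the proof of main theorem~\ref{Theorem.Transfer}. For $\lambda\geq\kappa+\omega$, a triple $(j,N,g)$ is a {\df $\lambda$-absorbing embedding for $\kappa$} if:
\begin{enumerate}
 \item $j:V_\zeta\to N$ is elementary with critical point $\kappa$, where $\zeta>\lambda$ is correct and $N$ is transitive.
 \item $g\in V$ is $N$-generic for a poset of rank less than $j(\kappa)$.
 \item $j\image V_\lambda$ belongs to $N[g]$ and has size less than $j(\kappa)$ there.
\end{enumerate}
We may take the poset to be the set of nonzero elements of a complete Boolean algebra of $N$. The model $N$ has the true $V_{\kappa+1}$. The set $V_\lambda$ belongs to $N[g]$, being the transitive collapse of $j\image V_\lambda$. Since the poset is small, $j\image V_\lambda$ is contained in a set $c\in N$ of size less than $j(\kappa)$ in $N$. In particular $\lambda<j(\kappa)$.

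\section{Proving the main theorems}

We first prove main theorem~\ref{Theorem.Transfer}, in three steps: a theorem on elementary submodels, the construction of absorbing embeddings, and the forcing. We then deduce main theorem~\ref{Theorem.Main}. In the first step, $V_\alpha$ always denotes a rank initial segment of the ground model.

\begin{theorem}\label{Theorem.Hull}
Suppose that $\rho$ is strongly compact, that $\theta<\rho$ is infinite, and that $\chi$ is correct with $\cof(\chi)>|V_{\rho+2}|$. Let $h$ be $V$-generic for a poset in $V_\theta$. In $V[h]$, suppose that $X\elesub V_\chi$ has size less than $\rho$, that $\theta,\rho\in X$, and that $a\of X\cap\theta$.

Then in $V[h]$ there is $Y\elesub V_\chi$ with $X\of Y$ and $Y\cap\theta=X\cap\theta$, whose transitive collapse $\pi:Y\to N$ has the following property: $\pi\image a\in N[g]$ for some $N$-generic filter $g\in V[h]$ on a poset of rank less than $\pi(\rho)$.
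\end{theorem}

\begin{proof}
The poset for $h$ need not belong to $X$, so we replace it by the lottery sum $\P$ of all posets in $V_\theta$. Then $\P\in X$ and $|\P|<\rho$, and $V[h]$ is a $\P$-extension. In any $\P$-extension, a {\df hull} is an elementary submodel of $V_\chi$ that has size less than $\rho$ and contains $\theta$ and $\rho$. For arbitrary sets $x$ and $x'$, write $x\sqsubseteq x'$ if $x\of x'$ and $x\cap\rho$ is an initial segment of $x'\cap\rho$. If $Y$ is a hull and $s\of V_{\rho+2}$ has size less than $\rho$, let
$$Y(s)=\{\,f(u)\mid f\in Y\text{ is a function and }u\in s^{<\omega}\cap\operatorname{dom}f\,\}.$$
This is a hull containing $Y\cup s$, by the Tarski--Vaught test, since the cofinality of $\chi$ ensures that $V_\chi$ contains Skolem functions on the relevant domains.

A {\df test} is a pair $t=(\gamma,\dot S)\in V_\rho$, where $\theta\leq\gamma<\rho$ and $\dot S$ is a $\P$-name for a set of pairs $(x,a')$ with $x\of\gamma$ and $a'\of x\cap\theta$. In a $\P$-extension $V[h']$, a pair $(Y,a')$ {\df passes} $t$ if $(Y\cap\gamma,a')\in\dot S^{h'}$. The test is {\df positive} if for every $f:\gamma^{<\omega}\to\gamma$ in $V$, some condition forces that $\dot S$ has a member whose first coordinate is closed under $f$. Let $\T\of V_\rho$ be the set of positive tests. Order it by putting $(\gamma',\dot S')\leq(\gamma,\dot S)$ if $\gamma'\geq\gamma$ and $\P$ forces that $(x\cap\gamma,a')\in\dot S$ for all $(x,a')\in\dot S'$. We use two facts.
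\begin{enumerate}
 \item[(a)] If $Y$ is a hull, $t\in Y$ is a test, and $(Y,a')$ passes $t$, then $t$ is positive. Otherwise $Y$ would contain a function $f$ witnessing the contrary, and $Y\cap\gamma$ would be closed under $f$.
 \item[(b)] If $t$ is positive and $p\in V_\chi$, then in some $\P$-extension there is a pair $(Y,a')$ passing $t$, where $Y$ is a hull containing $t$ and $p$. To see this, take $f:\gamma^{<\omega}\to\gamma$ coding enough Skolem functions that the Skolem hull of $x\cup\{\theta,\rho,t,p\}$ meets $\gamma$ in $x$ whenever $x$ is closed under $f$.
\end{enumerate}

\begin{sublemma}\label{Lemma.Capture}
In $V[h]$, if $Y\supseteq X$ is a hull and $D\in Y$ is dense in $\T$, then there is a hull $Y'\sqsupseteq Y$ such that $(Y',a)$ passes a test in $D\cap Y'$.
\end{sublemma}

\begin{proof}
In any $\P$-extension, call a pair $(x,a')$ with $x\of V_{\rho+1}$ {\df good} if there is $Z\elesub V_{\rho+1}$ of size less than $\rho$ such that $x\sqsubseteq Z$ and $(Z,a')$ passes a test in $D\cap Z$. If $x\sqsubseteq x'$ and $(x',a')$ is good, then so is $(x,a')$.

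It suffices to show that $(Y\cap V_{\rho+1},a)$ is good. Indeed, given a witness $Z$, let $Y'=Y(Z\cap\rho)$. Every function from $\rho^{<\omega}$ to $\rho$ in $Y$ belongs to $Z$, and so $Y'\cap\rho=Z\cap\rho$. Since $Y$ and $Z$ share a bijection of $\rho$ with $V_\rho$, we also have $Y'\cap V_\rho=Z\cap V_\rho$. So $Y'$ is as required.

Suppose, then, that $(Y\cap V_{\rho+1},a)$ is not good. Let $U\in Y$ be a fine $\rho$-complete ultrafilter of $V$ on $P_\rho(V_{\rho+1})$. By enlarging the points, we may assume that it concentrates on sets $C$ for which $C\cap\rho$ is an ordinal. Since $Y$ is covered by a set in $V$ of size less than $\rho$, there is $C\in\bigcap(U\cap Y)$. Then $C\cap\rho$ is an ordinal, and $Y\cap V_{\rho+1}\of C$ by fineness. Let $Y_1=Y(\{C\})$. If $f\in Y$ and $f(C)<\gamma\in Y\cap\rho$, then $f$ takes values below $\gamma$ almost everywhere. Hence $f$ is constant on a set in $U\cap Y$, and $f(C)\in Y$. This shows that $Y\sqsubseteq Y_1$. Therefore $Y\cap V_{\rho+1}\sqsubseteq Y_1\cap C$, and $(Y_1\cap C,a)$ is not good.

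Choose in $Y_1$ a surjection $u:\gamma\to C$ with $\theta\leq\gamma<\rho$, and a test $t_0=(\gamma,\dot S)$ such that $\dot S$ names the set of all $(x,a')$ for which $(u\image x,a')$ is not good. Since $u\image(Y_1\cap\gamma)=Y_1\cap C$, the pair $(Y_1,a)$ passes $t_0$. So $t_0\in\T$ by (a). Take $t\leq t_0$ in $D$. By (b), in some $\P$-extension there is a pair $(Y^*,a^*)$ passing $t$, where $Y^*$ is a hull containing $t$ and $u$. This pair also passes $t_0$, and so $(Y^*\cap C,a^*)$ is not good. But $C\cap\rho$ is an ordinal, and so $Y^*\cap C\sqsubseteq Y^*\cap V_{\rho+1}$. Thus $Y^*\cap V_{\rho+1}$ and $t$ witness that $(Y^*\cap C,a^*)$ is good, a contradiction.
\end{proof}

We return to $V[h]$, where $\rho$ is still inaccessible. If $(Y,a)$ passes a test belonging to the hull $Y$, and $Y\sqsubseteq Y'$, then $(Y',a)$ passes it too. Apply lemma~\ref{Lemma.Capture} to each dense set in $X$ in turn, taking unions at limits, and repeat this process $\omega$ times. The result is a hull $X'\sqsupseteq X$ such that
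$$H=\{\,t\in\T\cap X'\mid (X',a)\text{ passes }t\,\}$$
meets every dense subset of $\T$ that lies in $X'$. The set $H$ is upward closed in $\T\cap X'$. It is also directed, because the conjunction of two of its members is a test in $X'$ that $(X',a)$ passes, and such a test is positive by (a).

It remains to make the poset small. Let $U_0\in X'$ be a normal measure on $\rho$, choose $\nu\in\bigcap(U_0\cap X')$, and let $Y=X'(\{\nu\})$. By normality, $Y\cap V_\nu=X'\cap V_\rho$. In particular $Y\cap\theta=X\cap\theta$. Suppose that $f\in X'$ and that $f(\nu)$ is a dense subset of $\T\cap V_\nu$. By normality there is $D\of\T$ in $X'$ such that, for almost all $\alpha$, the set $f(\alpha)$ equals $D\cap V_\alpha$ and is dense in $\T\cap V_\alpha$. Then $D$ is dense in $\T$ and $f(\nu)=D\cap V_\nu$, so $H$ meets $f(\nu)$. Thus $g=\pi\image H$ is $N$-generic for $\pi(\T\cap V_\nu)$.

Finally, $X$ contains a sequence of tests $t_\xi=(\theta,\dot S_\xi)$, for $\xi<\theta$, where $\dot S_\xi$ names the set of pairs $(x,a')$ with $\xi\in a'$. We have $a=\{\,\xi\in Y\cap\theta\mid t_\xi\in H\,\}$, and so $\pi\image a\in N[g]$.
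\end{proof}

We now apply theorem~\ref{Theorem.Hull} inside the image under $e$ of a strong compactness ultrapower. The image of $\kappa$ will play the role of $\rho$.

\begin{theorem}\label{Theorem.Absorbing}
Under the hypotheses of main theorem~\ref{Theorem.Transfer}, there is a $\lambda$-absorbing embedding for $\kappa$ for every $\lambda\geq\kappa+\omega$.
\end{theorem}

\begin{proof}
Let $j_0:V\to M$ be the ultrapower by a fine $\kappa$-complete ultrafilter $U$ on $P_\kappa(V_\lambda)$. In $M$ there is a function $u$, with domain an ordinal $\theta\in[\kappa,j_0(\kappa))$, whose range contains $j_0\image V_\lambda$. Let
$$A=\{\,\xi<\theta\mid u(\xi)\in j_0\image V_\lambda\,\}.$$
Fix a correct $\zeta>\lambda$ with $\cof(\zeta)>|V_{\kappa+2}|$, and let $M_0=j_0(V_\zeta)$. Apply the hypothesis to $S=M_0$, obtaining $e:V\to W$ and $h$. Then $W[h]$ contains
$$X=e\image M_0\elesub e(M_0)\qquad\text{and}\qquad a=e\image A=e(A)\cap X.$$

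Let $M^*$ be the ultrapower of $W$ by $e(U)$, computed in $W$. This model is closed under $e(\kappa)$-sequences in $W$ and has the same $V_{e(\kappa)}$ as $W$. In particular, $h$ is $M^*$-generic for a poset of rank less than $e(\theta)$. By the smallness of this poset, $X$ is covered by a subset of $e(M_0)$ that lies in $W$ and has size less than $e(\kappa)$ there. This cover and an enumeration of it belong to $M^*$. Since $M^*[h]$ and $W[h]$ have the same bounded subsets of $e(\kappa)$, it follows that $X$ and $a$ belong to $M^*[h]$ and have size less than $e(\kappa)$ there.

In $M^*$ the cardinal $\rho=e(j_0(\kappa))$ is strongly compact, and $e(M_0)$ is the rank initial segment of height $\chi=e(j_0(\zeta))$. So theorem~\ref{Theorem.Hull} applies in $M^*$ to $\rho$, $e(\theta)$, $\chi$, $X$ and $a$. Let $\pi:Y\to N$ and $g$ be as it provides. These objects belong to $M^*[h]$, and hence to $V$.

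The map $i=\pi\circ e:M_0\to N$ is elementary. Since $Y\cap e(\theta)=e\image\theta$, it is the identity on $\theta+1$, and $\pi\image a=A$. Thus $A\in N[g]$, and $j=i\circ j_0:V_\zeta\to N$ has critical point $\kappa$. The poset for $g$ has rank less than $\pi(\rho)=j(\kappa)$. Finally,
$$j\image V_\lambda=i(u)\image A$$
belongs to $N[g]$, where it has size at most $\theta<j(\kappa)$.
\end{proof}

The third step turns absorbing embeddings into supercompactness. We want to add a reflection of $g$ at many cardinals below $\kappa$. We have no closure for the posets involved, so we use a forcing with finite stems and let $g$ guide the choice of conditions.

\begin{theorem}\label{Theorem.Radin}
Suppose that $\kappa$ has a $\lambda$-absorbing embedding for every $\lambda\geq\kappa+\omega$. Then there is a forcing notion $\R$ of size at most $2^\kappa$ that forces $\kappa$ to be supercompact. For each $\alpha<\kappa$, some condition of $\R$ forces that no subset of $\alpha$ is added.
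\end{theorem}

\begin{proof}
We define blocks and constraints by recursion on inaccessible cardinals $\gamma$. A {\df block} at $\gamma$ will be a triple $y=(\gamma_y,\B_y,f_y)$, where $\gamma_y=\gamma$ and $\B_y$ is a complete Boolean algebra. A {\df constraint} on $\gamma$ is a function $K$ assigning to each block $z\in V_\gamma$ a value $K(z)\in\B_z$. The constraints on $\gamma$ form a Boolean algebra under the pointwise operations. For $s\in V_\gamma$, let $K/s$ agree with $K$ on the blocks $z$ with $s\in V_{\gamma_z}$ and vanish elsewhere. To complete the definition of a block, we require that $f_y$ map the constraints on $\gamma_y$ into $\B_y$, with
$$f_y(K\wedge L)=f_y(K)\wedge f_y(L)\qquad\text{and}\qquad f_y(1/s)=1\text{ for all }s\in V_{\gamma_y}.$$
Thus $f_y$ is a $\B_y$-name for a filter of constraints, possibly improper.

If $K$ is a constraint and $y$ is in its domain, then $K\restrict y$ denotes the restriction of $K$ to the blocks in $V_{\gamma_y}$. Define the constraint $K^-$ by
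$$K^-(y)=K(y)\wedge f_y(K\restrict y).$$
The {\df diagonal meet} of constraints $H_s$ on $\kappa$, for $s\in V_\kappa$, is the constraint $y\mapsto\bigwedge\{\,H_s(y)\mid s\in V_{\gamma_y}\,\}$.

Suppose that $F$ is a filter, possibly improper, of constraints on $\kappa$, containing $1/s$ for every $s\in V_\kappa$. Let $(j,N,g)$ be an absorbing embedding, with $g$ generic for the complete Boolean algebra $\B$ of $N$. The model $N$ has the true constraints on $\kappa$, and $F\in N[g]$. Choose a name $\dot F$ for $F$ that is forced to be a filter containing every $1/s$, and let $f(K)$ be the Boolean value of $\check K\in\dot F$. Then $x=(\kappa,\B,f)$ is a block of $N$ of rank less than $j(\kappa)$, and
$$f(K)\in g\iff K\in F.$$
We say that
$$\mu=\{\,H\mid j(H)(x)\in g\,\}$$
is {\df derived from} $F$. It is an ultrafilter on the constraints on $\kappa$ containing every $1/s$. It is closed under diagonal meets, because the sequence $\langle j(H_s)(x)\mid s\in V_\kappa\rangle$ belongs to $N$ and $g$ is $N$-generic. Hence it is also $\kappa$-complete. Since $j(H)\restrict x=H$, we have $H^-\in\mu$ whenever $H\in\mu\cap F$.

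Define ultrafilters $\mu_\beta$ by recursion. Let $F_\beta=\bigcap_{\alpha<\beta}\mu_\alpha$, where $F_0$ is the improper filter. If some ultrafilter derived from $F_\beta$ fails to include $F_\beta$, let $\mu_\beta$ be one. The filters $F_\beta$ strictly decrease, so the recursion stops at some $\tau\geq1$. Put $F=F_\tau$. Each $F_\beta$ is $\kappa$-complete, closed under diagonal meets, and closed under $H\mapsto H^-$. Moreover,
\begin{equation}\tag{$*$}
\text{every ultrafilter derived from $F$ includes $F$.}
\end{equation}

An {\df entry} is a triple $(y,b,K)$, where $y\in V_\kappa$ is a block, $K$ is a constraint on $\gamma_y$, and $0<b\leq f_y(K)$. A {\df stem} is a finite sequence of entries in which everything preceding an entry $(y,b,K)$ belongs to $V_{\gamma_y}$. If the last block of a stem $s$ is $y$, then $H/s=H/y$. A condition in $\R$ is a pair $(s,H)$, where $s$ is a stem and $H\in F$. We put $(s',H')\leq(s,H)$ if:
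\begin{enumerate}
 \item $H'\leq H$.
 \item For each entry $(y,b,K)$ of $s$ there is an entry $(y,b',K')$ of $s'$ with $b'\leq b$ and $K'\leq K$.
 \item Every other entry $(z,c,L)$ of $s'$ satisfies $c\leq K(z)$ and $L\leq K\restrict z$. Here $K$ is the constraint of the first entry of $s$ above $z$, or $K=H$ if there is no such entry.
\end{enumerate}
This is a partial order of size at most $2^\kappa$.

\begin{sublemma}\label{Lemma.Prikry}
For each sentence $\varphi$ of the forcing language there is $H^*\in F$ such that, for every stem $s$, if some extension of $(s,H^*/s)$ of the form $(s\concat t,H')$ forces $\varphi$, then $(s,H^*/s)$ forces $\varphi$.
\end{sublemma}

\begin{proof}
Call a stem $s$ {\df favorable} if $(s,H)$ forces $\varphi$ for some $H\in F$. By taking a diagonal meet, fix $H_0\in F$ such that $(s,H_0/s)$ forces $\varphi$ for every favorable $s$. For each stem $s$ define a constraint $P_s$ by
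$$P_s(y)=\bigvee\{\,b\mid s\concat(y,b,K)\text{ is a favorable stem for some }K\,\}.$$
We claim that if $P_s\in\mu_\alpha$ for some $\alpha<\tau$, then $s$ is favorable.

The lemma follows from this claim. If $s$ is not favorable, then $\neg P_s\in F$. Let $H^*$ be the meet of $H_0$ with the diagonal meet of these constraints $\neg P_s$. Suppose that $(s\concat t,H')\leq(s,H^*/s)$ forces $\varphi$, so that $s\concat t$ is favorable. If $t=t'\concat(y,b,K)$, then the nonzero element $b$ lies below both $H^*(y)$ and $P_{s\concat t'}(y)$, and so $s\concat t'$ is favorable. Removing the entries of $t$ one at a time, we find that $s$ is favorable, as required.

To prove the claim, let $j$, $N$, $g$ and $x=(\kappa,\B,f)$ be the data from which $\mu_\alpha$ was derived. Since $j(P_s)(x)\in g$, genericity provides $b\in g$ and a constraint $K$ on $\kappa$ such that $s\concat(x,b,K)$ belongs to the image under $j$ of the set of favorable stems. In particular $b\leq f(K)$, and so $K\in F_\alpha$. Define
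\begin{align*}
S(y)&=\bigvee\{\,b'\mid s\concat(y,b',K\restrict y)\text{ is a favorable stem}\,\},\\
T(y)&=\bigwedge\{\,\neg f_y(L)\mid L\text{ is a constraint on }\gamma_y\text{ with }L^-\wedge(S\restrict y)=0\,\}.
\end{align*}
Then $K^-\in\mu_\beta$ for $\beta<\alpha$, and $S\in\mu_\alpha$ because $j(S)(x)\geq b$. Also $T\in\mu_\beta$ for $\alpha<\beta<\tau$. Indeed, if $j'$, $g'$ and $x'=(\kappa,\B',f')$ are the data for $\mu_\beta$, then $j'(T)(x')$ is the meet of the values $\neg f'(L)$ for those $L$ with $L^-\wedge S=0$. No such $L$ belongs to $F_\beta$, since otherwise $L^-$ and $S$ would both be in $\mu_\alpha$. So all of these values lie in $g'$, and so does their meet. We conclude that
$$H=\bigl(H_0\wedge(K^-\vee S\vee T)\bigr)/s$$
belongs to $F$.

Note that $S(y)\leq f_y(K\restrict y)$. Whenever $S(y)\neq0$, the condition
$$q_y=\bigl(s\concat(y,S(y),K\restrict y),\ H_0/y\bigr)$$
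forces $\varphi$, since the conditions obtained by replacing $S(y)$ with a term of its defining join are predense below it. So $(s,H)$ will force $\varphi$ if each of its extensions is compatible with some $q_y$.

Consider such an extension $(s'\concat t,H')$, where $t=\langle(y_i,b_i,K_i)\mid i<l\rangle$ consists of the entries above all those of $s$. By shrinking, we may assume that each $b_i$ lies below one of $K^-(y_i)$, $S(y_i)$ and $T(y_i)$. Let $m$ be least with $b_m\not\leq K^-(y_m)$, or let $m=l$ if there is no such index. For $i<m$ we may shrink $K_i$ so that $K_i\leq K\restrict y_i$. We next arrange that the entry following $v=s'\concat(t\restrict m)$ has the form $(y,c,L)$, with $c\leq S(y)$ and $L\leq K\restrict y$.

If $m<l$ and $b_m\leq S(y_m)$, it suffices to shrink $K_m$. Otherwise let $L_0=K_m/v$ if $m<l$, and let $L_0=H'/v$ if $m=l$. In either case there is a block $y$ with $c=L_0^-(y)\wedge S(y)\neq0$. For $m=l$, this is because $L_0^-$ and $S$ belong to $\mu_\alpha$. For $m<l$, it is because $0<b_m\leq T(y_m)\wedge f_{y_m}(L_0)$. We may then extend the condition by inserting the entry $(y,c,(L_0\wedge K)\restrict y)$ immediately after $v$.

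Finally, replace each constraint $L'$ occurring after the entry for $y$, including $H'$, by $L'/y$. Since $H\leq H_0$, the resulting condition extends $q_y$. This proves the claim and the lemma.
\end{proof}

Applying lemma~\ref{Lemma.Prikry} to both $\varphi$ and $\neg\varphi$, we obtain $H_\varphi\in F$ with the following two properties.
\begin{enumerate}
 \item[(i)] The condition $(\varnothing,H_\varphi)$ decides $\varphi$.
 \item[(ii)] If $s$ is a stem with last block $y$, then there is a stem $s'$ with last block $y$ such that $(s',H_\varphi/y)$ extends $(s,H_\varphi/y)$ and decides $\varphi$.
\end{enumerate}
For (ii), take any extension of $(s,H_\varphi/y)$ that decides $\varphi$, and let $s'$ be its stem up to and including the entry for $y$.

For $\alpha<\kappa$, let $\varphi$ assert that a subset of $\alpha$ is added. If $(\varnothing,H_\varphi)$ forced $\varphi$, we could take a name for such a subset and decide it completely, by (i) and the $\kappa$-completeness of $F$. So $(\varnothing,H_\varphi)$ forces $\neg\varphi$. This proves the second assertion of the theorem.

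Now let $G\of\R$ be $V$-generic and let $\lambda\geq\kappa$. We find in $V[G]$ a normal fine measure on the set $P_\kappa(\lambda)$ of subsets of $\lambda$ of order type less than $\kappa$. Fix a correct $\lambda'>\lambda$ and a $\lambda'$-absorbing embedding $(j,N,g)$ in $V$, with $j:V_\zeta\to N$. Let $x=(\kappa,\B,f)$ be a block obtained from $F$ as above. By $(*)$, we have $j(K)(x)\in g$ for every $K\in F$.

Let $\R_0$ consist of the stems of $j(\R)$ whose last block is $x$, ordered by clauses (2) and (3). Let $\R_1$ consist of the conditions of $j(\R)$ below $(\varnothing,1/x)$. Concatenation identifies $\R_0\times\R_1$ with a dense subset of the open set of conditions of $j(\R)$ that mention $x$. Put
$$G_0=\{\,s\concat(x,b,K)\mid (s,K)\in G,\ b\in g\text{ and }b\leq f(K)\,\}.$$
This is a filter on $\R_0$ belonging to $V[G]$, and we claim that it is $N$-generic. Let $D\in N$ be dense in $\R_0$, and let $(s,K)\in\R$. Consider the set of $b$ for which some $s'\concat(x,b,K')\in D$ extends $s\concat(x,f(K),K)$. This set belongs to $N$ and is dense below $f(K)\in g$, so it has a member $b\in g$. For the corresponding $s'$ and $K'$ we have $b\leq f(K')$, whence $K'\in F$ and $(s',K')\leq(s,K)$. Therefore
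$$\{\,(s',K')\in\R\mid s'\concat(x,b,K')\in D\text{ for some }b\in g\,\}$$
is dense in $\R$. It belongs to $V$ because $g$ does. So $G$ meets it, and $G_0$ meets $D$.

Take a $\B$-name in $N$ whose value under $g$ is $j\image\lambda$. Convert it to a $j(\R)$-name $\dot\sigma$ by reading the generic filter on $\B$ from the entries for $x$. Let $c\in N$ contain $j\image V_{\lambda'}$ and have size less than $j(\kappa)$ in $N$. By elementarity, (ii) holds for $j(\R)$ in $N$, and $j(F)$ is $j(\kappa)$-complete there. So there is a constraint $H^*=H^*/x$ in $j(F)$ lying below every member of $c\cap j(F)$, and below $H_\varphi$ for each sentence $\varphi$ of the form $\dot\sigma\in\dot a$ with $\dot a\in c$ a $j(\R)$-name.

Let $G_1\of\R_1$ be $V[G]$-generic with $(\varnothing,H^*)\in G_1$. Then $G_0\times G_1$ generates an $N$-generic filter $\hat G\of j(\R)$, and $\dot\sigma^{\hat G}=j\image\lambda$. If $(s,K)\in G$, then $H^*\leq j(K)$ and $j(K)\restrict x=K$, and so
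$$\bigl(s\concat(x,\ f(K)\wedge j(K)(x),\ K),\ H^*\bigr)$$
is a member of $\hat G$ extending $j(s,K)=(s,j(K))$. Hence $j$ lifts to an elementary embedding $j:V_\zeta[G]\to N[\hat G]$. It has critical point $\kappa$, it satisfies $j(\kappa)>\lambda$, and $j\image\lambda\in N[\hat G]$. Since $V_\zeta[G]=V[G]_\zeta$, it follows that $\kappa$ is regular in $V[G]$ and that
$$\mathcal U=\{\,B\in P(P_\kappa(\lambda))^{V[G]}\mid j\image\lambda\in j(B)\,\}$$
is a fine ultrafilter that is normal and $\kappa$-complete for sequences in $V[G]$.

It remains to see that $\mathcal U\in V[G]$. Each such $B$ has a name $\dot B\in V_{\lambda'}$, and $j(\dot B)\in c$. By (ii) and the genericity of $G_0$, there is $s\in G_0$ such that $(s,H^*)$ decides $\dot\sigma\in j(\dot B)$. This condition belongs to $\hat G$. Thus
$$\dot B^G\in\mathcal U\iff(s,H^*)\text{ forces }\dot\sigma\in j(\dot B)\text{ over $N$ for some }s\in G_0.$$
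The right side does not mention $G_1$, and all of its parameters lie in $V[G]$. So $\mathcal U\in V[G]$, and $\kappa$ is $\lambda$-supercompact there.
\end{proof}

Theorems~\ref{Theorem.Absorbing} and~\ref{Theorem.Radin} together prove main theorem~\ref{Theorem.Transfer}. To deduce main theorem~\ref{Theorem.Main}, we must iterate an ultrapower by long trees that do not belong to it. The next lemma reduces this to our hypothesis on short trees.

\begin{lemma}\label{Lemma.Iterability}
Suppose that $\delta$ is strongly compact and that $\CBH(\delta,\eta)$ holds. Let $e_0:V\to W_0$ be the ultrapower by a $\delta$-complete ultrafilter $U$. Then every nice normal tree $\tree$ on $W_0$ lying in $(e_0(\delta),e_0(\eta))$ can be continued.
\end{lemma}

\begin{proof}
Let $\tau$ be the length of $\tree$. When $\tau$ has uncountable cofinality, any cofinal branch is wellfounded, and so it suffices to find one.

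Suppose first that $\cof(\tau)\geq\delta$. Strong compactness gives an ultrapower embedding $k$ of $V$ with critical point at least $\delta$ such that $\tau^*=\sup k\image\tau<k(\tau)$. The predecessors of $\tau^*$ in the tree order of $k(\tree)$ form a closed unbounded subset of $\tau^*$. The set $k\image\tau$ is unbounded in $\tau^*$ and closed under countable suprema. Since $\cof(\tau^*)>\omega$, there are cofinally many $\alpha<\tau$ for which $k(\alpha)$ is a predecessor of $\tau^*$. These $\alpha$ are pairwise comparable in $\tree$, and so they generate a cofinal branch.

In the remaining cases, fix a sufficiently large correct $\Theta$. Choose $Z\elesub V_\Theta$ of size less than $\delta$, closed under countable sequences, containing $U$, $\delta$, $\eta$ and $\tree$, and with $Z\cap\tau$ cofinal in $\tau$. Let $\pi:\bar Z\to V_\Theta$ be the inverse of the transitive collapse, and let $\pi(\bar\tree)=\tree$. Then $\bar\tree$ is a tree on the model $\bar W$ that $\bar Z$ defines as its version of $W_0$. Since $W_0$ is closed under $\delta$-sequences, it contains $\bar\tree$ and $\pi\restrict\bar W$. So $W_0$ can copy $\bar\tree$ to a tree $\mathcal S$ on itself, with copy maps $\pi_\alpha:M_\alpha^{\bar\tree}\to M_\alpha^{\mathcal S}$.

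The models of $\mathcal S$ are wellfounded, because there are elementary maps $k_\alpha:M_\alpha^{\mathcal S}\to M_{\pi(\alpha)}^{\tree}$. We define these by induction, beginning with the identity. We maintain that they commute with the tree embeddings, that $k_\alpha\circ\pi_\alpha=\pi\restrict M_\alpha^{\bar\tree}$, and that for $\alpha<\beta$ the maps $k_\alpha$ and $k_\beta$ agree on sets of rank below the length of the $\alpha$-th extender of $\mathcal S$. The successor step is the shift lemma. At a limit $\alpha$, the map $\pi$ sends the branch below $\alpha$ into the branch below $\pi(\alpha)$, and $k_\alpha$ is the induced map on the direct limit. The agreement persists because, by normality, the later embeddings along these branches have critical points no smaller than the earlier lengths.

By elementarity, $W_0$ satisfies $\CBH(e_0(\delta),e_0(\eta))$, and so $\mathcal S$ can be continued. The copy maps then show that $\bar\tree$ can be continued. If $\tau$ is a successor, then $\bar Z$ sees this, and elementarity gives the same for $\tree$. If $\tau$ is a limit, let $\bar b$ be a cofinal wellfounded branch of $\bar\tree$. When $\cof(\tau)>\omega$, the set $\pi\image\bar b$ generates a cofinal branch of $\tree$. When $\cof(\tau)=\omega$, the branch $\bar b$ is generated by a countable subset, and so $\bar b\in\bar Z$. Then $\pi(\bar b)$ is a cofinal wellfounded branch of $\tree$, by elementarity and the correctness of $\Theta$.
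\end{proof}

\begin{proof}[Proof of main theorem~\ref{Theorem.Main}]
We verify the hypothesis of main theorem~\ref{Theorem.Transfer}. Given a set $S$, let $e_0:V\to W_0$ be the ultrapower by a fine $\delta$-complete ultrafilter on $P_\delta(S)$. In $W_0$ there is a function $u$, with domain some $\theta<e_0(\delta)$, whose range contains $e_0\image S$. Let $A=\{\,\xi<\theta\mid u(\xi)\in e_0\image S\,\}$.

By lemma~\ref{Lemma.Iterability} and theorem~\ref{Theorem.Woodin}, there is an iteration map $i:W_0\to W$, fixing all ordinals up to $e_0(\delta)$, such that $A\in W[h]$ for some $W$-generic $h\in V$ on a poset contained in $V_{i(e_0(\eta))}^W$. Let $e=i\circ e_0$, which is an extender embedding. The poset has rank at most $e(\eta)<e(\kappa)$. The set $e\image S=i(u)\image A$ belongs to $W[h]$ and has size at most $\theta$ there. So main theorem~\ref{Theorem.Transfer} gives statement (1).

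Statement (2) follows by performing the Laver preparation~\cite{Laver} afterward, and statement (3) by performing the iteration of Foreman, Magidor and Shelah~\cite{FMS}.
\end{proof}

\section{Consequences, limitations, and questions}

Under a proper class of Woodin cardinals, main theorem~\ref{Theorem.Main} takes a simple form. Let $\CBH$ assert that $\CBH(\delta,\eta)$ holds whenever $\delta$ is strongly compact and $\eta>\delta$.

\begin{corollary}\label{Corollary.Classes}
Assume $\CBH$.
\begin{enumerate}
 \item If there is a proper class of Woodin cardinals, then every sufficiently large strongly compact cardinal is a Laver indestructible supercompact cardinal in some set-forcing extension.
 \item If there are proper classes of Woodin cardinals and of strongly compact cardinals, then some set-forcing extension has a supercompact cardinal together with proper classes of both.
\end{enumerate}
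\end{corollary}

\begin{proof}
Apply main theorem~\ref{Theorem.Main} with $\delta$ the least strongly compact cardinal and $\eta$ the next Woodin cardinal. For (2), recall that small forcing preserves Woodinness and strong compactness.
\end{proof}

The conclusion of main theorem~\ref{Theorem.Main} cannot be raised very far. By~\cite{BHTU}, supercompactness cannot be replaced in statement (2) by superstrongness, extendibility, or any other property implying $\Sigma_3$-extendibility. In statement (1) it cannot be replaced by extendibility when there is no inaccessible cardinal above $\kappa$, since forcing creates no inaccessible cardinals. There is no conflict with~\cite{ApterHamkins} or with Hamkins's theorem that extensions with the approximation and cover properties have no new large cardinals~\cite{Approx}. Those results show that, when $\kappa$ is not already supercompact, the forcing $\R$ has no closure point below $\kappa$.

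The branch hypothesis entered only through lemma~\ref{Lemma.Iterability}, in order to make one set of ordinals generic over an iterate.

\begin{question}
Can the hypothesis of main theorem~\ref{Theorem.Transfer} be verified from a smaller strongly compact cardinal alone, with no Woodin cardinal and no iterability?
\end{question}

Theorem~\ref{Theorem.Radin} assumes nothing below $\kappa$. An affirmative answer to the next question would therefore settle the equiconsistency problem.

\begin{question}
Does every strongly compact cardinal have $\lambda$-absorbing embeddings for all $\lambda$?
\end{question}

Finally, we produce only one supercompact cardinal at a time. Radin forcing adds Prikry sequences below $\kappa$, and so one should not expect $\R$ to preserve smaller strongly compact cardinals.

\begin{question}
Do the hypotheses of corollary~\ref{Corollary.Classes}(2) imply the consistency of two supercompact cardinals?
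\end{question}

\end{document}
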